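\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\gro}[3]{\langle #1,#2\rangle_{#3}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\diam}{\operatorname{diam}}

\title{A counterexample to P.~Hall's conjecture on marginal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We build a two-generator group in which the marginal subgroup of a certain word has finite index, while its verbal subgroup is infinite cyclic. This disproves a conjecture of P.~Hall (Problem 2.45(b) of the Kourovka Notebook). The group is a central extension of a free Burnside group.
\end{abstract}

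\maketitle
\tableofcontents

\section{Introduction}

Let $w$ be a group word and $G$ a group. The \emph{verbal subgroup} $w(G)$ is generated by the values of $w$ in $G$. The \emph{marginal subgroup} $w^*(G)$ consists of the elements $a$ such that multiplying one argument of $w$ by $a$ never changes the value \cite{Hal40}. For the commutator word these are the derived subgroup and the center, and a theorem of I.~Schur says that the first is finite whenever the second has finite index.

P.~Hall conjectured that every word behaves in this way: if $w^*(G)$ has finite index, then $w(G)$ is finite and its order divides a power of that index. See \cite{Tur64} and \cite[\S4.2]{Rob72}. The conjecture entered the Kourovka Notebook in 1967 as Problem 2.45(b). Finiteness is known for outer commutator words \cite{Tur64}, and for all words in linear groups \cite{Mer67}. Yu.\,G.~Kleiman showed that the divisibility statement can fail \cite{Kle83}. The 2026 issue of the Notebook records that the question of finiteness is still open \cite{Kou}.

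The closest earlier result concerns another conjecture of Hall. S.\,V.~Ivanov found a word which takes finitely many values in some group and yet has an infinite verbal subgroup there \cite{Iva89}, see also \cite[\S39]{Ols91}. A marginal subgroup of finite index is a stronger requirement, since the values must then be computed in a finite quotient. We show that even this does not force finiteness.

\begin{theo}\label{thm:hall}
For every sufficiently large prime $n$ there is a word $w(x,y)$ with the following property. For every non-trivial cyclic group $\Lambda$ there is a two-generator group $G$ such that $w^*(G)$ has index $n^2$ and $w(G)$ is isomorphic to $\Lambda$. In particular, taking $\Lambda=\Z$, a marginal subgroup of finite index can correspond to an infinite verbal subgroup.
\end{theo}

\medskip\noindent\textbf{Central extensions of Burnside groups.}
Theorem~\ref{thm:hall} is a consequence of a more general statement. The values of $w$ on non-commuting pairs of a free Burnside group can be prescribed at will, subject only to invariance under conjugation.

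\begin{theo}\label{thm:main}
For every sufficiently large prime $n$ there is a word $w(x,y)$, with zero exponent sum in each variable, having the following property. Let $B$ be a free Burnside group of exponent $n$ and finite rank at least $2$, and let $\Lambda$ be an abelian group. Let $f\colon B\times B\to\Lambda$ be a map which is invariant under simultaneous conjugation and trivial on commuting pairs. Then there is a central extension
\[
1\to\Lambda\to \tilde B\xrightarrow{\ \pi\ } B\to 1
\]
such that $w(x,y)=f(\pi(x),\pi(y))$ for all $x,y\in\tilde B$.
\end{theo}

The proof uses the geometric approach to periodic groups of T.~Delzant and M.~Gromov \cite{DG08}, in the form developed by R.~Coulon \cite{Cou14,Cou16}. The group $B$ is the limit of hyperbolic groups $G_k$ acting on spaces $X_k$. One passes from $X_k$ to $X_{k+1}$ by rescaling, attaching cones along the axes of the short elements, and killing the $n$-th powers of these elements. The idea we take from \cite{Cou16} is that a few numerical invariants can be kept within fixed bounds, so that all the steps take place at one scale.

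We use this uniformity to make a single word work for all pairs $(x,y)$. We look at a pair at the moment when the last of $x$, $y$ and $xy$ acquires finite order. That element is then a rotation of small angle about the apex of a cone, and certain fixed powers of it are rotations of large angle. A word $u$ built from such powers translates along a line of apices, from which the pair can be read off up to conjugacy. The relations $u(x,y)^n=1$ are imposed at the very next step. They are independent, so each of them can be given its own value in the center.

Two ingredients have classical predecessors. Giving central values to independent Burnside relations goes back to S.\,I.~Adian \cite{Adi71} and to I.\,S.~Ashmanov and A.\,Yu.~Ol'shanskii \cite{AO85}, and it underlies Ivanov's example. Words whose value determines their arguments up to conjugacy were constructed in free groups by Ivanov \cite{Iva98}. The new point is Proposition~\ref{prop:rigid}, which provides this rigidity uniformly along the sequence $(G_k)$.

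\medskip\noindent\textbf{Outline of the paper.}
Section~\ref{sec:hyp} collects the hyperbolic geometry that we need. Section~\ref{sec:sc} recalls the small cancellation theorem and explains how central extensions descend to the quotient. In Section~\ref{sec:approx} we fix all the parameters and study one step of the approximation. Section~\ref{sec:word} is devoted to the word $u$. Both theorems are proved in Section~\ref{sec:appli}.

\section{Hyperbolic geometry}\label{sec:hyp}

\subsection{Definitions}

Our conventions are those of \cite[\S\S2--3]{Cou16}, where the facts quoted without proof in this section can be found. Let $X$ be a geodesic space. We write $|p-q|$ for the distance, $B(p,r)$ for open balls and $Y^{+r}$ for the closed $r$-neighborhood of $Y$. The Gromov product is $\gro pqo=\frac12(|p-o|+|q-o|-|p-q|)$. We assume that $X$ is $\delta$-hyperbolic for some $\delta>0$, that is,
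\[
\gro p{p''}o\geq\min\{\gro p{p'}o,\gro{p'}{p''}o\}-\delta\qquad\text{for all }o,p,p',p''.
\]
A subset $Y$ is \emph{$\alpha$-quasi-convex} if $d(p,Y)\leq\gro q{q'}p+\alpha$ for all $p\in X$ and $q,q'\in Y$. Geodesics are $3\delta$-quasi-convex. The \emph{hull} of a set is the union of the $(1,\delta)$-quasi-geodesics joining two of its points. It is $6\delta$-quasi-convex.

The stability of local quasi-geodesics has the following standard consequence.

\begin{lemm}\label{lem:broken}
There is a universal constant $L_0$ with the following property. Let $L\geq L_0\delta$. Let $(v_j)_{j\in\Z}$ satisfy $|v_j-v_{j+1}|\geq L$ and $\gro{v_{j-1}}{v_{j+1}}{v_j}\leq3\delta$. Then $|v_i-v_j|\geq|i-j|(L-8\delta)$, and the broken geodesic through the $v_j$ is a quasi-geodesic. Two such broken geodesics with the same endpoints at infinity are at Hausdorff distance at most $20\delta$.
\end{lemm}

\subsection{Isometries}

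Let $g$ be an isometry of $X$. Its translation length $[g]$ and stable translation length $[g]^\infty$ satisfy $[g]^\infty\leq[g]\leq[g]^\infty+32\delta$. We put
\[
\Fix(g,r)=\{p:|gp-p|\leq r\},\qquad A_g=\{p:|gp-p|<[g]+8\delta\}.
\]
For all points $p,p',q$ we have
\begin{align}
|gp-p|&\geq2d(p,A_g)+[g]-6\delta,\label{eq:axis}\\
|gq-q|&\leq\max\{|gp-p|,|gp'-p'|\}+2\gro p{p'}q+6\delta.\label{eq:convex}
\end{align}
Let $L_S\geq500$ be the universal stability constant of \cite[\S2.2]{Cou16}. If $g$ is loxodromic, its \emph{cylinder} $Y_g$ is the $20\delta$-neighborhood of the union of the $L_S\delta$-local $(1,\delta)$-quasi-geodesics joining its two fixed points at infinity. If $[g]>L_S\delta$, then $A_g\subset Y_g$.

The next lemma is a form of the ``thinness'' of loxodromic isometries, compare \cite[\S2.1]{CFH25}.

\begin{lemm}\label{lem:thin}
If $g$ is loxodromic, then for every point $p$,
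\[
d(p,Y_g)\leq\tfrac12|gp-p|+L_S^2\,\delta\left(1+\delta/[g]^\infty\right).
\]
\end{lemm}

\begin{proof}
By \eqref{eq:axis}, $d(p,A_g)\leq\frac12|gp-p|+3\delta$. This suffices if $[g]^\infty>L_S\delta$. Otherwise let $j$ be the least integer with $j[g]^\infty>L_S\delta$. The isometry $g^j$ moves each point of $A_g$ by at most $j(L_S+40)\delta$. By \eqref{eq:axis} again, such a point is within $j(L_S+40)\delta/2+3\delta$ of $A_{g^j}\subset Y_g$. We conclude with $j\leq1+L_S\delta/[g]^\infty$.
\end{proof}

We also need the coarse version of Serre's lemma for trees.

\begin{lemm}\label{lem:serre}
If the isometries $x$, $y$ and $xy$ have finite order, then some point is moved by at most $200\delta$ by each of them.
\end{lemm}

\begin{proof}
Choose $a\in A_x$ and $a'\in A_y$ with $|a-a'|\leq d(A_x,A_y)+\delta$. Let $p$ be the midpoint of a geodesic $[a,a']$ and put $l=|p-a|$. We have $|xa-a|\leq40\delta$, and $|x^{-1}p-p|\geq2l-8\delta$ by \eqref{eq:axis}. Hence $\gro{x^{-1}p}ap\geq l-24\delta$. In the same way $|yp-p|\geq 2l-8\delta$ and $\gro{yp}{a'}p\geq l-24\delta$.

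Suppose that $l>26\delta$. Since $\gro a{a'}p=0$, hyperbolicity gives $\gro{x^{-1}p}{yp}p\leq2\delta$. Both $|x^{-1}p-p|$ and $|yp-p|$ then exceed $2\gro{x^{-1}p}{yp}p+6\delta$. By \cite[Chapitre~9, Lemme~2.3]{CDP90} this makes $xy$ loxodromic, which is absurd. So $l\leq26\delta$, and $x$ and $y$ move $p$ by at most $92\delta$.
\end{proof}

\subsection{Group invariants}

Let $n\geq100$ be a prime. We say that the action of a group $G$ on $X$ is \emph{of type $n$} if
\begin{itemize}
\item $X$ is proper, and the action is proper, cocompact and non-elementary;
\item every elementary subgroup of $G$ is infinite cyclic or has order $1$ or $n$.
\end{itemize}
In this case every element is loxodromic or has finite order. For $h$ loxodromic, $E(h)=\Stab(Y_h)$ is the unique maximal elementary subgroup containing $h$. It is infinite cyclic and equal to its normalizer. We call $h$ \emph{primitive} if it generates $E(h)$.

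Let $A(G,X)$ be the supremum of $\diam(A_g^{+13\delta}\cap A_h^{+13\delta})$ over the pairs $(g,h)$ which generate a non-elementary subgroup and satisfy $[g],[h]\leq L_S\delta$. For an action of type $n$ the invariant $\nu$ of \cite{Cou16} equals $1$, so the estimate of \cite[\S3.5]{Cou16} on overlaps of axes gives the following.

\begin{prop}\label{prop:overlap}
Assume that the action is of type $n$. If $g$ and $h$ are loxodromic and $E(g)\neq E(h)$, then
\[
\diam\left(Y_g^{+5\delta}\cap Y_h^{+5\delta}\right)\leq3\max\{[g]^\infty,[h]^\infty\}+A(G,X)+1000\delta.
\]
\end{prop}

\section{Small cancellation theory}\label{sec:sc}

In this section $G$ has an action of type $n$ on $X$. Let $\mathcal P$ be a union of finitely many conjugacy classes of primitive loxodromic elements. We put
\[
\mathcal Q=\{(\langle h^n\rangle,Y_h):h\in\mathcal P\},\qquad K=\langle h^n:h\in\mathcal P\rangle,\qquad\bar G=G/K.
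\]
Let $\Delta(\mathcal Q)$ be the supremum of $\diam(Y^{+5\delta}\cap Y'^{+5\delta})$ over distinct members $(H,Y)$, $(H',Y')$ of $\mathcal Q$. Let $T(\mathcal Q)$ be the infimum of $[g]$ over the non-trivial elements $g$ of the groups $H$.

\subsection{The cone-off}

Fix $\rho>0$. The cone over a cylinder $Y$ is $Y\times[0,\rho]$ with $Y\times\{0\}$ collapsed to a point $v$, its \emph{apex}. The distance $d$ between $(q,r)$ and $(q',r')$ is given by
\[
\cosh d=\cosh r\cosh r'-\sinh r\sinh r'\cos\min\{\pi,|q-q'|_Y/\sinh\rho\},
\]
where $|\cdot|_Y$ is the length metric of $Y$. The \emph{cone-off} $\dot X$ is obtained by gluing these cones to $X$ along $Y\times\{\rho\}$, for all $(H,Y)\in\mathcal Q$. The inclusion $X\to\dot X$ is $1$-Lipschitz. Conversely, for $p,p'\in X$ and $s<\rho$,
\begin{equation}\label{eq:compare}
|p-p'|_{\dot X}\leq2s\quad\Longrightarrow\quad|p-p'|_X\leq\pi\sinh s.
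\end{equation}
On $B(v,\rho/4)$ the metric of $\dot X$ is that of the cone. See \cite[\S4]{Cou16} for these facts.

Let $\zeta\colon\dot X\to\bar X=\dot X/K$ be the projection. The images of the apices are called the apices of $\bar X$. Distinct apices are at distance at least $2\rho$. A point of $\bar X$ outside $\zeta(X)$ lies in a ball $B(\bar v,\rho)$ around an apex, and its distances to $\bar v$ and to $\zeta(X)$ add up to $\rho$.

\subsection{The small cancellation theorem}

\begin{theo}[Delzant--Gromov, Coulon]\label{thm:sc}
There are universal constants $\delta_0,\delta_1,\Delta_0,\rho_0>0$ and, for each $\rho\geq\rho_0$, constants $\kappa,a_0>0$ depending only on $\rho$, with the following property. Assume that $\delta\leq\delta_0$, $\Delta(\mathcal Q)\leq\Delta_0$ and $T(\mathcal Q)\geq10\pi\sinh\rho$.
\begin{enumerate}
\item The space $\bar X$ is geodesic and $\delta_1$-hyperbolic. The action of $\bar G$ on $\bar X$ is of type $n$.
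\item Let $h\in\mathcal P$ and let $v$ be the apex of the cone over $Y_h$. The stabilizer of $\bar v=\zeta(v)$ has order $n$ and is generated by the image of $h$. The map $\zeta$ induces an isometry from $B(v,\rho/2)/\langle h^n\rangle$ onto $B(\bar v,\rho/2)$.
\item Every non-trivial element of $K$ moves every point of $X$ by at least $\rho/5$ in $\dot X$.
\item Let $\bar Z\subset\bar X$ be $10\delta_1$-quasi-convex and disjoint from the balls $B(\bar v,\rho/2)$ around the apices. Every preimage of a point of $\bar Z$ lies in a set $Z\subset\dot X$ such that:
\begin{itemize}
\item $\zeta$ maps $Z$ isometrically onto $\bar Z$;
\item the projection $G\to\bar G$ maps $\Stab(Z)$ isomorphically onto $\Stab(\bar Z)$;
\item if $\bar g$ moves every point of $\bar Z$ by at most $\rho/10$, then it has a preimage $g$ with $|gp-p|_{\dot X}=|\bar g\zeta(p)-\zeta(p)|$ for all $p\in Z$.
\end{itemize}
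\item $A(\bar G,\bar X)\leq A(G,X)+a_0$.
\item Suppose that every loxodromic element of $G$ which stabilizes no cylinder of $\mathcal Q$ has stable length at least $l$. Then every loxodromic element of $\bar G$ has stable length at least $\min\{\kappa l,\delta_1\}$.
\end{enumerate}
\end{theo}

Points (1) and (2) are in \cite[Theorem~6.11]{Cou14} and \cite[\S5.1, \S5.3]{Cou16}. The isometry in (2) is stated in this form in \cite[\S4]{Cou18}. Points (3) and (4) are in \cite[\S5.2]{Cou16}, and points (5) and (6) in \cite[\S5.4]{Cou16}.

\subsection{Central extensions}

\begin{prop}\label{prop:free}
There is a universal constant $\theta$ such that, if $T(\mathcal Q)\geq\theta\max\{\delta,\Delta(\mathcal Q)\}$, then $K$ is the free product of a subfamily $\mathcal S$ of the groups $\langle h^n\rangle$, $h\in\mathcal P$. Moreover each of the groups $\langle h^n\rangle$ is conjugate in $K$ to a member of $\mathcal S$.
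\end{prop}

\begin{proof}
We use two results of F.~Dahmani, V.~Guirardel and D.~Osin. By \cite[Proposition~6.23]{DGO17}, for a suitable universal $\theta$ the groups $\langle h^n\rangle$ form a very rotating family on a hyperbolic cone-off, whose apices are separated enough for \cite[Theorem~5.3]{DGO17} to apply. That theorem says that the group generated by such a family is the free product of some of the rotation groups, and that each of its elements is loxodromic on the cone-off or lies in a rotation group. This gives $\mathcal S$.

The $K$-conjugates of the members of $\mathcal S$ form a very rotating family for $K$ on the same space, and they still generate $K$. For $h\in\mathcal P$, the element $h^n$ fixes an apex. So it lies in a group $\langle h'^n\rangle$ of this smaller family. Then $E(h)=E(h')$, whence $\langle h^n\rangle=\langle h'^n\rangle$.
\end{proof}

\begin{prop}\label{prop:central}
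Assume the hypothesis of Proposition~\ref{prop:free}. Let $\tilde G$ be a central extension of $G$ by $\Lambda$. In each conjugacy class of subgroups $\langle h\rangle$, $h\in\mathcal P$, choose one subgroup, a generator $h$ of it, and any lift $\tilde r\in\tilde G$ of $h^n$. Then the normal closure $\tilde K$ of these lifts meets $\Lambda$ trivially. Hence $\tilde G/\tilde K$ is a central extension of $\bar G$ by $\Lambda$.
\end{prop}

\begin{proof}
The group $G$ acts on $\tilde G$ by conjugation. The normalizer of $\langle h^n\rangle$ is $\langle h\rangle$, whose preimage in $\tilde G$ is abelian. Thus $g\tilde rg^{-1}$ depends only on the subgroup $H=g\langle h^n\rangle g^{-1}$. We denote it by $\tilde r_H$, and its image in $G$ by $r_H$.

The elements $r_H$, $H\in\mathcal S$, form a free basis of $K$. Let $\sigma\colon K\to\tilde G$ be the homomorphism which sends them to the $\tilde r_H$. It is a section over $K$. Any other $H$ is of the form $kH_0k^{-1}$ with $k\in K$ and $H_0\in\mathcal S$. Therefore $\sigma(r_H)=\sigma(k)\tilde r_{H_0}\sigma(k)^{-1}=\tilde r_H$. It follows that $\sigma(K)=\tilde K$, and the image of a section meets $\Lambda$ trivially.
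\end{proof}

\section{Approximation of Burnside groups}\label{sec:approx}

\subsection{Parameters}\label{sec:param}

We fix the following constants once and for all, in this order. First
\[
r_0=600\delta_1,\qquad r_1=\pi\sinh(3r_0),\qquad C_0=2r_0+r_1,\qquad C=30C_0.
\]
Choose $\rho\geq\max\{\rho_0,100C,L_0\delta_1\}$, which determines $\kappa$ and $a_0$. Put
\[
R=\max\{36\rho,\ L_S^2\delta_1/\kappa\},\qquad D=3R+2a_0+1000\delta_1.
\]
Choose $\lambda\in(0,1/2]$ so small that
\[
\lambda\delta_1\leq\delta_0,\qquad\lambda D\leq\Delta_0,\qquad\lambda\rho\leq\delta_1,\qquad\lambda L_S^2\leq1,\qquad\kappa\lambda R\leq\delta_1.
\]
Put $\varepsilon=\kappa\lambda R$. Let $m$ be an integer with $m\lambda\varepsilon\geq\pi\sinh\rho$, and let $b=100m$. Finally, $n$ is any prime such that
\[
n\geq b^{13}\qquad\text{and}\qquad n\varepsilon\geq\theta D.
\]

\begin{defi}\label{def:adm}
An action of a group $G$ on a geodesic $\delta_1$-hyperbolic space $X$ is \emph{admissible} if
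\begin{itemize}
\item[(A1)] it is of type $n$;
\item[(A2)] $A(G,X)\leq2a_0$;
\item[(A3)] $[g]^\infty\geq\varepsilon$ for every loxodromic $g\in G$;
\item[(A4)] every $g\neq1$ of finite order fixes a point $q$ such that $|p-q|\leq\frac12|gp-p|+3\rho$ for all $p\in X$.
\end{itemize}
\end{defi}

Until the end of Section~\ref{sec:word} we fix an admissible action of $G$ on $X$. Let $\mathcal P$ be the set of primitive loxodromic elements $h$ with $[h]^\infty\leq R$. It consists of finitely many conjugacy classes, because the action is proper and cocompact. Measured in $X$, we have $\Delta(\mathcal Q)\leq D$ by Proposition~\ref{prop:overlap}, and $T(\mathcal Q)\geq n\varepsilon$. So Propositions~\ref{prop:free} and~\ref{prop:central} apply, and Theorem~\ref{thm:sc} applies to the rescaled space $X'=\lambda X$.

We write $\dot X$ for the cone-off of $X'$, and we call the resulting pair $(\bar G,\bar X)$ the \emph{successor} of $(G,X)$. It satisfies (A1)--(A3) by points (1), (5) and (6) of Theorem~\ref{thm:sc}, the last one with $l=\lambda R$. Condition (A4) is checked in Proposition~\ref{prop:succ}.

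\subsection{Rotations}

For an apex $\bar v$ of $\bar X$, let $t_{\bar v}$ be the generator of $\Stab(\bar v)$ given by Theorem~\ref{thm:sc}(2). It is well defined up to inversion, and $\bar gt_{\bar v}\bar g^{-1}=t_{\bar g\bar v}^{\pm1}$ for $\bar g\in\bar G$. For $s\in\Z$ we write $\|s\|$ for the distance from $s$ to $n\Z$.

\begin{lemm}\label{lem:rot}
If $\|s\|\geq m$, then $\gro{\bar p}{t_{\bar v}^s\bar p}{\bar v}\leq2\delta_1$ for every $\bar p\in\bar X$. Moreover a non-trivial element of $\bar G$ fixes at most one apex.
\end{lemm}

\begin{proof}
Write $t=t_{\bar v}$, and let $h\in\mathcal P$ be a corresponding element. If $j\equiv s$ modulo $n$, then $h^j$ moves each point of $X'$ by at least $m\lambda\varepsilon\geq\pi\sinh\rho$. By the formula for the metric of the cone and Theorem~\ref{thm:sc}(2), we get $\gro{\bar q}{t^s\bar q}{\bar v}=0$ whenever $|\bar q-\bar v|\leq\rho/4$.

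If $|\bar p-\bar v|>\rho/4$, take $\bar q$ on a geodesic $[\bar v,\bar p]$ at distance $\rho/4$ from $\bar v$. Hyperbolicity, applied to the chain $\bar q,\bar p,t^s\bar p,t^s\bar q$, gives $\min\{\rho/4,\gro{\bar p}{t^s\bar p}{\bar v}\}\leq2\delta_1$. This proves the first assertion.

Since $n$ is prime, each non-trivial element of $\Stab(\bar v)$ has $t^m$ among its powers. By the first assertion $t^m$ fixes no other apex.
\end{proof}

\subsection{Elliptic elements}

We will repeatedly use the following observation.
\begin{itemize}
\item[$(*)$] If $\bar g$ moves a point $\bar p$ by at most $r$, and $d(\bar p,\zeta(X'))>r$, then $\bar g$ fixes the apex $\bar v$ such that $\bar p\in B(\bar v,\rho)$.
\end{itemize}
Indeed, in this situation $|\bar g\bar v-\bar v|<2(\rho-r)+r<2\rho$.

\begin{lemm}\label{lem:ell}
Let $\bar g\in\bar G$ be a non-trivial element of finite order.
\begin{enumerate}
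\item If $\bar g$ fixes an apex $\bar v$, then every point of $\Fix(\bar g,r_0)$ is within $\rho+C_0$ of $\bar v$.
\item If $\bar g$ fixes no apex, then it fixes a point $\bar q$ such that every point of $\Fix(\bar g,r_0)$ is within $C_0$ of $\bar q$. Moreover, if $o\in\dot X$ and $\zeta(o)\in\Fix(\bar g,r_0)$, then $\bar g$ has a preimage $g$ of finite order with $|go-o|_{\dot X}\leq r_0$.
\end{enumerate}
\end{lemm}

\begin{proof}
We begin with (2). The hull $\bar Z$ of $\Fix(\bar g,r_0)$ is non-empty, $\bar g$-invariant and $6\delta_1$-quasi-convex. By \eqref{eq:convex}, $\bar g$ moves its points by at most $2r_0$. By $(*)$ it lies within $2r_0$ of $\zeta(X')$. Lift it to a set $Z$ by Theorem~\ref{thm:sc}(4), arranging that $o\in Z$ if $o$ is given. Let $g$ be the preimage of $\bar g$ in $\Stab(Z)$. It has the same order as $\bar g$, and it moves each point of $Z$ as much as $\bar g$ moves its image. This proves the last sentence of (2).

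Let $q\in X'$ be the fixed point of $g$ given by (A4). Every $p\in Z$ is within $2r_0$ of a point $p'\in X'$. We have $|gp'-p'|_{\dot X}\leq6r_0$, so $|gp'-p'|_{X'}\leq r_1$ by \eqref{eq:compare}. Now (A4) gives
\[
|p'-q|_{X'}\leq r_1/2+3\lambda\rho\leq r_1.
\]
Hence $\bar Z$ lies within $2r_0+r_1=C_0$ of $\bar q=\zeta(q)$.

We turn to (1). Let $\bar p\in\Fix(\bar g,r_0)$ with $|\bar p-\bar v|>\rho$. Let $\bar Z$ be the part of a geodesic $[\bar v,\bar p]$ outside $B(\bar v,\rho/2)$. Its points are moved by at most $2r_0$, and $\bar v$ is the only apex fixed by $\bar g$. By $(*)$, the set $\bar Z$ avoids the balls of radius $\rho/2$ around all the apices, and $\bar p$ is within $2r_0$ of $\zeta(X')$.

Theorem~\ref{thm:sc}(4) provides a lift $Z$ of $\bar Z$ and a preimage $g$ of $\bar g$ which moves the points of $Z$ by at most $2r_0$. The initial point of $Z$ is at distance $\rho/2$ from an apex $v$ above $\bar v$, so $g$ fixes $v$. Thus $g$ is loxodromic on $X$, and $Y_g$ is the base of the cone with apex $v$. As before, the endpoint of $Z$ is within $2r_0$ of a point $p'\in X'$ with $|gp'-p'|_{X'}\leq r_1$. Lemma~\ref{lem:thin} and (A3) give
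\[
d_{X'}(p',Y_g)\leq\frac{r_1}2+\lambda L_S^2\delta_1+\frac{L_S^2\delta_1^2}{\kappa R}\leq\frac{r_1}2+2\delta_1\leq r_1.
\]
Consequently $|\bar p-\bar v|\leq2r_0+r_1+\rho$.
\end{proof}

\begin{prop}\label{prop:succ}
The successor of an admissible action is admissible.
\end{prop}

\begin{proof}
Only (A4) remains to be checked. By Lemma~\ref{lem:ell}, a non-trivial element $\bar g$ of finite order fixes a point $\bar q$ such that $\Fix(\bar g,r_0)$ lies within $2\rho$ of $\bar q$. This set contains $A_{\bar g}$, so (A4) follows from \eqref{eq:axis}.
\end{proof}

\subsection{Torsion pairs}

To a pair $(x,y)$ of elements of a group we associate
\[
x_1=x,\qquad x_2=y,\qquad x_3=(xy)^{-1},
\]
with indices read modulo $3$. Each of the pairs $(x_i,x_{i+1})$ determines $(x,y)$ and generates the same subgroup. We call $(x,y)$ a \emph{torsion pair} if $x_1$, $x_2$ and $x_3$ have finite order.

\begin{defi}
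A torsion pair of $\bar G$ is \emph{fresh} if $x$ and $y$ do not commute and at least one of $x_1,x_2,x_3$ fixes an apex of $\bar X$.
\end{defi}

\begin{lemm}\label{lem:pair}
Let $(x,y)$ be a non-commuting torsion pair of $\bar G$. There is a point of $\zeta(X')$ which each $x_i$ moves by at most $r_0$. If $(x,y)$ is not fresh, then it is the image of a torsion pair of $G$.
\end{lemm}

\begin{proof}
Lemma~\ref{lem:serre} provides a point moved by at most $r_0/3$ by each $x_i$. Stabilizers of apices are abelian, so by $(*)$ this point is within $r_0/3$ of a point $\zeta(o)$ with $o\in X'$. The latter is moved by at most $r_0$.

Suppose that no $x_i$ fixes an apex. By Lemma~\ref{lem:ell}(2), each $x_i$ has a preimage $g_i$ of finite order which moves $o$ by at most $r_0$. The product $g_1g_2g_3$ lies in $K$ and moves $o$ by at most $3r_0<\rho/5$. By Theorem~\ref{thm:sc}(3) it is trivial. So $(g_1,g_2)$ is a torsion pair.
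\end{proof}

\section{A rigid word}\label{sec:word}

For $i=1,2,3$ consider the \emph{block}
\[
u_i=x_i^{\,b^{4i-3}}\;x_{i+1}^{-1}\;x_i^{\,b^{4i-2}}\;x_{i+1}\;x_i^{\,b^{4i-1}}\;x_{i+1}\;x_i^{\,b^{4i}},
\]
which has seven syllables. Let $u(x,y)=u_1u_2u_3$. This section is devoted to the following statement.

\begin{prop}\label{prop:rigid}
Let $(x,y)$ be a fresh pair of $\bar G$.
\begin{enumerate}
\item The element $u(x,y)$ is loxodromic and primitive, and its stable length in $\bar X$ is at most $R$.
\item If $(x',y')$ is a fresh pair such that $\langle u(x',y')\rangle$ is conjugate to $\langle u(x,y)\rangle$, then $(x',y')$ is conjugate to $(x,y)$.
\end{enumerate}
\end{prop}

Everything below takes place in $\bar X$, so we drop the bars on points and group elements.

\subsection{Lines of apices}

Let $v$ be an apex. The \emph{angle} at $v$ between two points $p$ and $p'$ is
\[
\angle_v(p,p')=\min\left\{\|s\|:\gro{t_v^sp}{p'}v\geq\rho/2\right\}\in\mathbf N\cup\{\infty\}.
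\]
It is symmetric in $p$ and $p'$, and invariant under $\bar G$.

\begin{lemm}\label{lem:angle}
Suppose that $\gro{t_v^sp}{p'}v\geq\rho/2$. Then $\angle_v(p,p')$ differs from $\|s\|$ by less than $m$. If $\|s\|\geq m$, then $\gro p{p'}v\leq3\delta_1$.
\end{lemm}

\begin{proof}
If $s'$ satisfies the same hypothesis, then $\gro{t_v^sp}{t_v^{s'}p}v\geq\rho/2-\delta_1$. Lemma~\ref{lem:rot} gives $\|s-s'\|<m$, whence the first assertion. For the second, hyperbolicity and Lemma~\ref{lem:rot} give
\[
\min\{\gro p{p'}v,\rho/2\}\leq\gro p{t_v^sp}v+\delta_1\leq3\delta_1.\qedhere
\]
\end{proof}

A \emph{line} is a sequence $(v_j)_{j\in\Z}$ of apices such that
\[
2\rho\leq|v_j-v_{j+1}|\leq2\rho+C\qquad\text{and}\qquad\gro{v_{j-1}}{v_{j+1}}{v_j}\leq3\delta_1.
\]
By Lemma~\ref{lem:broken} a line has two endpoints at infinity.

\begin{lemm}\label{lem:line}
Two lines with the same endpoints coincide, up to a shift and possibly a reversal of the indices.
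\end{lemm}

\begin{proof}
By Lemma~\ref{lem:broken}, a vertex of one line is within $20\delta_1$ of the broken geodesic defined by the other. So it is within $\rho+C/2+20\delta_1<2\rho$ of a vertex of the other line. Two apices this close are equal. Hence the lines have the same vertices. By Lemma~\ref{lem:broken} again, two distinct vertices of a line are consecutive exactly when their distance is less than $3\rho$.
\end{proof}

We say that the vertex $v_j$ of a line has \emph{level} $k\geq1$ if
\[
b^k/2\leq\angle_{v_j}(v_{j-1},v_{j+1})\leq3mb^k.
\]
Since $b=100m$, a vertex has at most one level.

\subsection{The line of a fresh pair}

Fix a fresh pair $(x,y)$, and write $u=u(x,y)$. We call $x_i$ \emph{new} if it fixes an apex, which we then denote by $v(x_i)$. Let $o\in\zeta(X')$ be the point given by Lemma~\ref{lem:pair}.

Suppose that $x_i$ is new, and let $v=v(x_i)$. We record three facts.
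\begin{itemize}
\item By Lemma~\ref{lem:ell}(1), $\rho\leq|o-v|\leq\rho+C_0$.
\item We have $\gro o{x_io}v\geq\rho-r_0/2$. By Lemma~\ref{lem:rot}, $x_i=t_v^s$ with $1\leq|s|<m$.
\item The element $x_{i+1}$ does not fix $v$, because it does not commute with $x_i$.
\end{itemize}
If $x_i$ is not new, then by Lemma~\ref{lem:ell}(2) all its powers move $o$ by at most $2C_0$.

We say that a syllable $x_i^{b^k}$ of $u$ is \emph{active}, of \emph{rank} $k$, if $x_i$ is new. Every other syllable of $u$ moves $o$ by at most $2C_0$. Let $(a_j)_{j\in\Z}$ be the active syllables of the periodic word $\cdots uuu\cdots$, in order. Let $g_j$ be the element represented by the part of this word preceding $a_j$, counted from a fixed origin at the beginning of a copy of $u$. Thus $g_{j+1}=g_ja_jc_j$, where $c_j$ is a product of at most $14$ inactive syllables. Put
\[
\tau_j=g_ja_jg_j^{-1},\qquad p_j=g_jo,\qquad q_j=\tau_jp_j,
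\]
and let $z_j$ be the apex fixed by $\tau_j$. If $a_j$ has rank $k$, then
\begin{equation}\label{eq:tau}
\tau_j=t_{z_j}^{\,sb^k}\qquad\text{for some $s$ with }1\leq|s|<m.
\end{equation}
The points $p_j$ and $q_j$ are at a distance between $\rho$ and $\rho+C_0$ from $z_j$, and $|q_j-p_{j+1}|\leq28C_0$. In particular $|z_j-z_{j+1}|\leq2\rho+C$. There are two cases.
\begin{itemize}
\item If $z_j\neq z_{j+1}$, then $|z_j-z_{j+1}|\geq2\rho$, and therefore
\begin{equation}\label{eq:distinct}
\gro{q_j}{z_{j+1}}{z_j}\geq\rho-C,\qquad\gro{p_{j+1}}{z_j}{z_{j+1}}\geq\rho-C.
\end{equation}
\item If $z_j=z_{j+1}$, then
\begin{equation}\label{eq:equal}
\gro{q_j}{p_{j+1}}{z_j}\geq\rho-C.
\end{equation}
\end{itemize}
The second case cannot occur inside a block $u_i$, since there $c_j=x_{i+1}^{\pm1}$ does not fix $v(x_i)$. It can only occur when $a_j$ ends a block and $a_{j+1}$ begins one. In particular three consecutive $z_j$ are never equal. Let $(v_j)$ be the sequence obtained from $(z_j)$ by deleting the repetitions.

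\begin{lemm}\label{lem:levels}
The sequence $(v_j)$ is a line. A vertex which comes from one active syllable has the rank of that syllable as its level. A vertex which comes from two active syllables has the larger of their ranks as its level.
\end{lemm}

\begin{proof}
Let $v$ be a vertex, and let $v^-$ and $v^+$ be the previous and the next one.

If $v=z_j$ comes from one syllable, put $\tau=\tau_j$ and consider the chain
\[
\tau v^-,\quad q_j,\quad v^+.
\]
If $v=z_j=z_{j+1}$ comes from two syllables, put $\tau=\tau_{j+1}\tau_j$ and consider the chain
\[
\tau v^-,\quad\tau_{j+1}q_j,\quad q_{j+1},\quad v^+.
\]
By \eqref{eq:distinct} and \eqref{eq:equal}, consecutive terms of either chain have Gromov product at least $\rho-C$ at $v$. Hence $\gro{\tau v^-}{v^+}v\geq\rho-C-2\delta_1\geq\rho/2$.

Let $k$ be the rank, or the larger of the two ranks. In the second case the two ranks are distinct, as one is in $\{4,8,12\}$ and the other in $\{1,5,9\}$. By \eqref{eq:tau} we can write $\tau=t_v^s$ with
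\[
b^k-mb^{k-1}\leq|s|\leq2mb^k.
\]
Since $2mb^{12}\leq n/2$, we have $\|s\|=|s|\geq m$. Lemma~\ref{lem:angle} now shows that $\gro{v^-}{v^+}v\leq3\delta_1$ and that $v$ has level $k$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rigid}}

The element $u$ shifts the line $(v_j)$ by at least $3$ and at most $12$ steps. It is therefore loxodromic, with the same endpoints as the line, and
\[
[u]^\infty\leq12(2\rho+C)\leq36\rho\leq R.
\]

The levels $4i-2$ and $4i-1$ can only come from the second and third active syllables of the block $u_i$. They occur if and only if $x_i$ is new. In that case the vertices of level $4i-2$ form a single $\langle u\rangle$-orbit. Each of them has exactly one neighbor of level $4i-1$, namely the next vertex. We fix $i$ such that $x_i$ is new, and a vertex $v=v_j$ of level $4i-2$.

Let $g\in E(u)$. By Lemma~\ref{lem:line} it maps the line to itself, and it preserves the levels. After multiplying $g$ by a power of $u$, we may assume that it fixes $v_j$. It then fixes $v_{j+1}$ as well, so it is trivial by Lemma~\ref{lem:rot}. Thus $E(u)=\langle u\rangle$, which completes the proof of (1).

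We now read the pair off the line. Let $g$ be the prefix preceding the active syllable which gives $v$. Put
\[
a=gx_ig^{-1},\qquad c=gx_{i+1}g^{-1},\qquad e=b^{4i-2},\qquad e'=b^{4i-1}.
\]
Then $a$ fixes $v$ and $c$ does not. The shape of the block $u_i$ gives
\begin{equation}\label{eq:four}
v_{j-1}=cv,\qquad v_j=v,\qquad v_{j+1}=a^ecv,\qquad v_{j+2}=a^eca^{e'}cv.
\end{equation}

Let $(x',y')$ be as in (2). After conjugating it we may assume that $\langle u(x',y')\rangle=\langle u\rangle$. By Lemma~\ref{lem:line} the two pairs have the same line, with the same levels. So $x'_i$ is new, and $v$ comes from the second active syllable of the block $u_i(x',y')$. The two lines have the same orientation, because $v_{j+1}$ is the only neighbor of $v$ of level $4i-1$. Hence \eqref{eq:four} also holds for a pair $(a',c')$ which is conjugate to $(x'_i,x'_{i+1})$ and satisfies $a'v=v$.

The expressions of $v_{j-1}$ give $c'v=cv$. Those of $v_{j+1}$ then show that $a^{-e}a'^e$ fixes the two apices $v$ and $cv$, so $a^e=a'^e$. Both $a$ and $a'$ lie in a group of prime order $n>b$, and therefore $a'=a$.

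Since $c^{-1}c'$ fixes $v$, we have $c'=ca^s$ for some $s$. The expressions of $v_{j+2}$ give
\[
a^eca^{e'}cv=a^eca^{e'}a^scv.
\]
So $a^s$ fixes $cv$ and is trivial. Consequently $(a',c')=(a,c)$. The pairs $(x_i,x_{i+1})$ and $(x'_i,x'_{i+1})$ are thus conjugate, and so are $(x,y)$ and $(x',y')$.\qed

\section{Applications}\label{sec:appli}

\subsection{Prescribing the values of a word}

Let $\alpha$ and $\beta$ be the exponent sums of $x$ and $y$ in $u(x,y)$. We define
\[
w(x,y)=u(x,y)^n\,x^{-\alpha n}\,y^{-\beta n}.
\]
Both exponent sums of $w$ vanish. Hence, given a central extension $\tilde G$ of a group $G$ and elements $x,y\in G$, the value of $w$ on lifts of $x$ and $y$ does not depend on the lifts. We denote it by $\tilde w(x,y)\in\tilde G$. It has three elementary properties.
\begin{itemize}
\item It is equivariant under conjugation.
\item It is trivial if $\langle x,y\rangle$ is cyclic, since the preimage of a cyclic group is abelian.
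\item It is a lift of $u(x,y)^n$ if $x^n=y^n=1$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take $n$ as in Section~\ref{sec:param}, and the word $w$ above.

\medskip\noindent\textbf{The approximating groups.}
Let $G_0$ be a free group of the same rank as $B$. Let $X_0$ be its Cayley tree with edges of length $2L_S\delta_1$, viewed as a $\delta_1$-hyperbolic space. This action is admissible, as $G_0$ is torsion-free and its non-trivial elements have translation length greater than $L_S\delta_1\geq\varepsilon$. By Proposition~\ref{prop:succ} we can define $(G_{k+1},X_{k+1})$ to be the successor of $(G_k,X_k)$, for every $k$.

All the relations added are $n$-th powers. At each step stable lengths are multiplied by at most $\lambda\leq1/2$. By (A3) and (A1), every element of $G_0$ eventually has order dividing $n$. So the direct limit of the $G_k$ is $B$. We still write $f$ for its pull-back to $G_k\times G_k$.

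For $k\geq1$, the fresh pairs of $G_k$ are defined with respect to the apices created in the construction of $X_k$ from $X_{k-1}$. By convention $G_0$ has no fresh pair.

We are going to construct central extensions $\tilde G_k$ of $G_k$ by $\Lambda$, each one a quotient of the previous one, with the following property.
\begin{itemize}
\item[$(\mathrm P_k)$] For every torsion pair $(x,y)$ of $G_k$ which is not fresh, $\tilde w(x,y)=f(x,y)$ in $\tilde G_k$.
\end{itemize}

\medskip\noindent\textbf{Initialization.}
Put $\tilde G_0=G_0\times\Lambda$. The only torsion pair of $G_0$ is $(1,1)$, so $(\mathrm P_0)$ holds.

\medskip\noindent\textbf{Induction.}
Suppose that $\tilde G_k$ satisfies $(\mathrm P_k)$. Let $\mathcal P_k$ be the set of primitive loxodromic elements of $G_k$ whose stable length is at most $R$. Choose one representative $(x,y)$ in each conjugacy class of fresh pairs of $G_k$. By Proposition~\ref{prop:rigid} the corresponding elements $h=u(x,y)$ belong to $\mathcal P_k$, and they generate pairwise non-conjugate subgroups. For such an element we take
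\[
\tilde r=\tilde w(x,y)\,f(x,y)^{-1}
\]
as a lift of $h^n$. For the remaining conjugacy classes of subgroups $\langle h\rangle$, $h\in\mathcal P_k$, we choose the lifts arbitrarily. Proposition~\ref{prop:central} yields a quotient $\tilde G_{k+1}$ of $\tilde G_k$ which is a central extension of $G_{k+1}$ by $\Lambda$.

Since $f$ is invariant under conjugation, the equality $\tilde w=f$ holds in $\tilde G_{k+1}$ on the image of every fresh pair of $G_k$. Together with $(\mathrm P_k)$ this gives:
\begin{itemize}
\item[$(\mathrm P'_k)$] The equality $\tilde w=f$ holds in $\tilde G_{k+1}$ on the image of every torsion pair of $G_k$.
\end{itemize}

Now let $(x,y)$ be a torsion pair of $G_{k+1}$ which is not fresh. If $x$ and $y$ commute, they generate a finite group, which is cyclic by (A1). Then $\tilde w(x,y)$ and $f(x,y)$ are both trivial. Otherwise $(x,y)$ is the image of a torsion pair of $G_k$ by Lemma~\ref{lem:pair}, and $(\mathrm P'_k)$ applies. This proves $(\mathrm P_{k+1})$.

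\medskip\noindent\textbf{Direct limit.}
Let $\tilde B$ be the direct limit of the groups $\tilde G_k$. The group $\Lambda$ embeds in each of them, so $\tilde B$ is a central extension of $B$ by $\Lambda$. Every pair of elements of $B$ is the image of a torsion pair of $G_k$ for $k$ large enough. By $(\mathrm P'_k)$ it satisfies $\tilde w=f$ in $\tilde B$.
\end{proof}

\subsection{Marginal subgroups}

\begin{proof}[Proof of Theorem~\ref{thm:hall}]
Let $B$ be the free Burnside group of rank $2$ and exponent $n$, and let $\varphi\colon B\to(\Z/n\Z)^2$ be its abelianization. Let $z$ be a generator of $\Lambda$. Define
\[
f(x,y)=\begin{cases}z&\text{if $\varphi(x)$ and $\varphi(y)$ generate $(\Z/n\Z)^2$,}\\1&\text{otherwise.}\end{cases}
\]
This map is invariant under conjugation. Two commuting elements of $B$ come from a commuting torsion pair of some $G_k$, so they generate a cyclic group. Hence $f$ is trivial on commuting pairs. Let $G=\tilde B$ be the central extension given by Theorem~\ref{thm:main}, and let $\psi=\varphi\circ\pi\colon G\to(\Z/n\Z)^2$.

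The values of $w$ in $G$ are exactly $1$ and $z$, so $w(G)=\Lambda$. If $a_1,a_2\in G$ lift a basis of $B$, then $w(a_1,a_2)=z$. Thus $a_1$ and $a_2$ generate $G$.

The value $w(x,y)$ depends only on $\psi(x)$ and $\psi(y)$, so $\ker\psi$ is contained in $w^*(G)$. Conversely, if $\psi(a)\neq0$, we can choose $y$ such that $\psi(a)$ and $\psi(y)$ generate $(\Z/n\Z)^2$. Then $w(a,y)=z\neq w(1,y)$, and $a$ is not marginal. Hence $w^*(G)=\ker\psi$, which has index $n^2$.
\end{proof}

\end{document}
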